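\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[letterpaper,margin=1.3in]{geometry}

\newcommand{\FF}{\mathbf{F}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Zh}{\widehat{\ZZ}}
\newcommand{\minus}{\smallsetminus}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

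\title{The anabelian conjecture for singular affine schemes over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}\label{sec:intro}
Fix a prime $p$ and an algebraic closure $\FF$ of $\FF_p$.
Let $X$ be a connected affine scheme of finite type over $\FF_p$; it may be
singular, reducible, and of mixed dimension.
Write $X^\perf$ for its perfection and $\pi_1(X)$ for its \'etale fundamental
group. The structure morphism gives a homomorphism
$\deg:\pi_1(X)\to\Gal(\FF/\FF_p)=\Zh$, and the pair $(\pi_1(X),\deg)$ depends
only on $X^\perf$. Let $Y$ be a second such scheme.

\begin{theorem}\label{th:main}
If there is an isomorphism of profinite groups $\pi_1(X)\to\pi_1(Y)$ which
preserves the degree, then $X^\perf$ and $Y^\perf$ are isomorphic.
\end{theorem}

For smooth curves this is Tamagawa's solution of Grothendieck's anabelian
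conjecture over finite fields~\cite[0.6, 4.3]{Tamagawa}.
The closest published results I know in higher dimension concern function
fields (Pop~\cite{Pop}, Bogomolov--Tschinkel~\cite{BT}), or small open subsets
of smooth varieties in characteristic zero (Schmidt--Stix~\cite{SS}), or else
start from the whole \'etale topos over an infinite finitely generated field
(Voevodsky~\cite{Voevodsky}, Carlson--Haine--Wolf~\cite{CHW}).
Achinger proved that every connected affine $\FF_p$-scheme is a
$K(\pi,1)$~\cite{Achinger}, which raises the question whether all affine
varieties in characteristic $p$ are anabelian.
Theorem~\ref{th:main} answers it over finite fields, with no restriction on
the singularities.

\begin{remarks}
\begin{enumerate}[label=(\roman*)]
\item Unlike for smooth curves, the degree cannot be omitted. Consider the
subrings
\[
A=\{f:f(0)=f(1)\},\qquad A'=\{f:f(0)=f(1)^p\}
\]
of $\FF_{p^2}[t]$. Their spectra have isomorphic fundamental
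groups,\footnote{A finite \'etale covering of either spectrum is a covering $T$
of the line together with an isomorphism of schemes $T_0\to T_1$ between its
fibers. This isomorphism lies over the identity of $\FF_{p^2}$ for $A$, and
over the other automorphism for $A'$. Composition with the absolute Frobenius
of $T_1$ is an equivalence between the two categories.}
but $A^\perf$ contains a field with $p^2$ elements and $A'^{\,\perf}$ does not.
\item If $X$ and $Y$ are schemes over a finite field $k$, the isomorphism
in~\eqref{th:main} becomes $k$-linear after composition with a power of
Frobenius.
\end{enumerate}
\end{remarks}

Under a connectedness hypothesis we can also account for all the isomorphisms.
The hypothesis below holds if $X$ is geometrically unibranch, and if $X$ has
depth $\geq2$ at its closed points, e.g.\ for any complete intersection of
dimension $\geq2$. It cannot be dropped (remark~\ref{rem:twist}).

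\begin{theorem}\label{th:isom}
Suppose that $\dim X>0$, and that every connected finite \'etale covering of
$X$ stays connected when finitely many closed points are removed.
Then every degree-preserving isomorphism $\pi_1(X)\to\pi_1(Y)$ is induced, up
to an inner automorphism, by an isomorphism $X^\perf\to Y^\perf$, and the
latter is unique up to a power of Frobenius.
\end{theorem}

Tamagawa's argument needs a smooth curve in two places.
He first recognizes the decomposition groups of closed points by counting
rational points on coverings with the trace formula. By Achinger's theorem the
fundamental group knows the cohomology of every covering, but on a singular
scheme this does not count points: each point enters with a weight, which is a
trace on the dualizing complex, and nothing prevents the weights from
cancelling. In \S\ref{sec:local} we use Artin--Schreier coverings to make all
the weights equal, and a theorem of Laumon to make them nonzero.

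He then recovers the function field from divisors and the Riemann--Roch
theorem. We instead recover the Zariski topology (\S\ref{sec:topology}).
The point is that in characteristic $p$ the line minus two points is finite
\'etale over the line, so that every function factors through it after a finite
\'etale covering and becomes visible to Kummer theory.
Once the curves on $X$ are known, Tamagawa's theorem applies to each of them,
and in \S\ref{sec:curves} we assemble the results.

\section{Adapting Tamagawa's local theory to singular schemes}\label{sec:local}
We may assume $X$ and $Y$ reduced. We identify a variety over $\FF$ with its
set of $\FF$-points. Let $\Fr$ be the automorphism $\lambda\mapsto\lambda^p$ of
$\FF$; the power $\Fr^c$ makes sense for $c\in\Zh$.

Let $\Spec R_X$ be a universal covering of $X$, and $\Pi_X=\pi_1(X)$ the group
of automorphisms of $R_X$ over $\OO(X)$. Choose an embedding $\FF\subset R_X$,
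so that $g\in\Pi_X$ acts on $\FF$ by $\Fr^{\deg g}$.
Let $\wt X$ be the set of $\FF$-algebra homomorphisms $R_X\to\FF$.
Elements of $R_X$ are functions on $\wt X$, and $\Pi_X$ acts on $\wt X$ so that
$(gf)(gx)=g(f(x))$. The degree maps the stabilizer $D_x$ of $x\in\wt X$
isomorphically onto an open subgroup of $\Zh$.

For an open subgroup $H\subset\Pi_X$ put
\[
k_H:=\FF^H,\quad X_H:=\Spec R_X^H,\quad \ol X_H:=X_H\otimes_{k_H}\FF,\quad
\Delta_H:=H\cap\ker(\deg).
\]
Then $\ol X_H=\wt X/\Delta_H$ is a connected affine variety over $\FF$ with
fundamental group $\Delta_H$.
For the rest of the paper we fix a degree-preserving isomorphism
$\alpha:\Pi_X\to\Pi_Y$, and we write $Y_H$, $\ol Y_H$ for $Y_{\alpha(H)}$,
$\ol Y_{\alpha(H)}$.

\begin{theorem}\label{th:local}
There is a unique bijection $\varphi:\wt X\to\wt Y$ such that
$D_{\varphi(x)}=\alpha(D_x)$ for every $x$.
It satisfies $\varphi(gx)=\alpha(g)\varphi(x)$.
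\end{theorem}

Call a closed subgroup $D\subset\Pi_X$ a \emph{section} if the degree maps it
isomorphically onto an open subgroup of $\Zh$, and put $k:=\FF^D$.
A \emph{neighborhood} of $D$ is an open subgroup $H\supset D$ with $k_H=k$.
The neighborhoods have intersection $D$, so $R_X=R_X^D\otimes_k\FF$, and the
set of fixed points of $D$ is
\begin{equation}\label{eq:fixed}\tag{$*$}
\wt X^D=\Hom_k(R_X^D,k)=\varprojlim\nolimits_H X_H(k).
\end{equation}

\begin{lemma}\label{lem:separate}
Suppose the section $D$ fixes a point $x$. Then every neighborhood $H$ of $D$
contains a neighborhood $H'$ such that the image of $X_{H'}(k)$ in $X_H(k)$
consists of the image of $x$ alone. In particular $D$ fixes no other point.
\end{lemma}
\begin{proof}
Since $X_H(k)$ is finite, it is enough to exclude one point $x'\in X_H(k)$
different from the image of $x$. Choose $f\in R_X^H$ with $f(x)=0$ and
$\Tr_{k/\FF_p}f(x')\neq0$. There is exactly one $y\in R_X$ with $y^p-y=f$ and
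$y(x)=0$. It is therefore fixed by $D$, hence by some neighborhood
$H'\subset H$. The equation $y^p-y=f(x')$ has no solution in $k$, so no point
of $X_{H'}(k)$ lies over $x'$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{th:local}]
Fix a prime $\ell\neq p$ and let $K$ be the $\QQ_\ell$-dualizing complex of
$X$. Its pullback to any $X_H$ is the dualizing complex of $X_H$.

\textsc{Step 1.} Let $H$ be open and $k=k_H$. For $z\in X_H(k)$ let $w(z)$ be
the trace of the geometric Frobenius of $k$ on the stalk of $K$ at $z$.
As $R\Gamma_c(\ol X_H,K)$ is dual to $R\Gamma(\ol X_H,\QQ_\ell)$, the trace
formula reads
\[
N(X_H):=\sum_{z\in X_H(k)}w(z)
=\sum_i(-1)^i\Tr\big(\sigma\mid H^i(\ol X_H,\QQ_\ell)\big),
\]
where $\sigma\in H/\Delta_H=\Gal(\FF/k)$ is the arithmetic Frobenius.
Achinger's theorem~\cite[1.1]{Achinger} says that on a connected affine
$\FF_p$-scheme the cohomology of a locally constant constructible sheaf is that
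of the fundamental group. Thus
$H^i(\ol X_H,\ZZ/\ell^n)=H^i(\Delta_H,\ZZ/\ell^n)$, the right side depends
only on $(H,\deg)$, and $N(X_H)=N(Y_H)$.

\textsc{Step 2.} Let $x\in\wt X$. We claim that for some open subgroup
$D\subset D_x$, the geometric Frobenius of $\FF^D$ has nonzero trace on $K_x$.
By Laumon~\cite{Laumon}, the Euler characteristics with and without compact
support of any variety over $\FF$ are equal. Apply this to $\ol X_{\Pi_X}$ and
to the complement in it of the image of $x$. It follows that the local
cohomology at that point has Euler characteristic $1$, and so does its dual
$K_x$. The trace on $K_x$ of the $n$-th power of Frobenius is therefore
$\sum m_j\lambda_j^n$, with distinct nonzero $\lambda_j$ and integers $m_j$ of
sum $1$. By Vandermonde it is nonzero for some $n\geq1$.

\textsc{Step 3.} Take $D$ as in step 2 and put $k=\FF^D$.
By lemma~\ref{lem:separate}, for every small enough neighborhood $H$ of $D$,
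all points of the nonempty set $X_H(k)$ have the same image in $X(k)$ as $x$.
So they have the same nonzero weight, and $N(Y_H)=N(X_H)\neq0$.
Hence the finite sets $Y_H(k)$ are nonempty, and by~\eqref{eq:fixed} the
section $\alpha(D)$ fixes a point $\varphi(x)$.

By lemma~\ref{lem:separate}, $\varphi(x)$ is the only point fixed by an open
subgroup of $\alpha(D_x)$. As $D_x$ is commutative,
$\alpha(D_x)\subset D_{\varphi(x)}$. The same construction for $\alpha^{-1}$
gives an inverse to $\varphi$ and the opposite inclusion. Uniqueness and
equivariance follow from the characterization of $\varphi(x)$.
\end{proof}

Put $\psi:=\varphi^{-1}$. For each $H$ we get mutually inverse bijections
between $\ol X_H$ and $\ol Y_H$, again denoted $\varphi$ and $\psi$, which
commute with $\Gal(\FF/k_H)$.

\section{On an argument of Bogomolov and Tschinkel}\label{sec:topology}
The purpose of this section is the following theorem.

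\begin{theorem}\label{th:homeo}
For every $H$, the map $\varphi:\ol X_H\to\ol Y_H$ is a homeomorphism for the
Zariski topology.
\end{theorem}

We read off the values of a unit from its Kummer class, as
in~\cite{Voevodsky}. Lemma~\ref{lem:cusp} is Nakamura's characterization of
inertia by weights~\cite{Nakamura}, and the use of the Hodge index theorem in
lemma~\ref{lem:pencil} to extract a pencil from $\ell$-adic divisors follows
Bogomolov and Tschinkel~\cite{BT}.

Let $k_n\subset\FF$ be the field with $q_n:=p^{n!}$ elements. If $Z$ is a set
of $\FF$-points of a variety defined over a finite field, let $\#_nZ$ be the
number of its $k_n$-rational points; this makes sense for large $n$, and is
preserved by $\varphi$. By Lang--Weil, $\#_nZ\sim q_n^d$ if $Z$ is irreducible
and locally closed of dimension $d$.

Put $\Zh':=\prod_{\ell\neq p}\ZZ_\ell$; this ring acts on $\FF^\times$ by
exponentiation. For a finite field $k\subset\FF$ one has
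$H^1(k,\Zh'(1))=k^\times$. So if $V$ is a smooth geometrically connected
variety over $k$, a class $\kappa\in H^1(V,\Zh'(1))$ defines by restriction to
points a function $[\kappa]:V(\FF)\to\FF^\times$.

\begin{lemma}\label{lem:density}
If $\kappa$ is nonzero on $V_\FF$, then every level set $Z$ of $[\kappa]$
satisfies $\#_nZ=o(q_n^{\dim V})$.
\end{lemma}
\begin{proof}
For some $\ell$ the homomorphism $\pi_1(V_\FF)\to\ZZ_\ell(1)$ is nonzero, hence
has infinite image. So the order $e_m$ of the geometric monodromy group of the
$\mu_{\ell^m}$-torsor defined by $\kappa$ tends to infinity with $m$.
This torsor has the same Frobenius at all $k_n$-points of $Z$. By Chebotarev,
$\limsup_n q_n^{-\dim V}\#_nZ\leq1/e_m$.
\end{proof}

Let $W\subset\ol Y_H$ be closed and irreducible of positive dimension.
By de Jong~\cite[4.1]{deJong} there are a smooth connected projective variety
$S$ over $\FF$, a strict normal crossings divisor $E=\bigcup_{i\in I}E_i$ on
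it, and a proper, surjective, generically finite map $V:=S\minus E\to W$.
We call this an \emph{alteration} of $W$. Varieties, maps and functions over
$\FF$ are tacitly descended to a large enough finite field $k$.
Over $k$ the groups $\OO(V)^\times$ and $\Pic V$ are finitely generated, so
$H^1(V,\Zh'(1))=\OO(V)^\times\otimes\Zh'$.
Let $\Lambda\subset\ZZ^I$ be the group of divisors of units of $V$.
Each class $\kappa$ has a divisor
$\dv\kappa\in\Lambda\otimes\Zh'\subset\Zh'^{\,I}$, and
\begin{equation}\label{eq:product}\tag{$\dagger$}
\dv\kappa=\sum a_j\dv v_j\quad\Longrightarrow\quad
[\kappa]=\text{constant}\cdot\prod v_j^{a_j}
\end{equation}
for units $v_j$ and $a_j\in\Zh'$. If $\dv\kappa\neq0$, then $\kappa$ is nonzero
on every dense open subset of $V_\FF$.

Let $P:=\A^1\minus\{0,1\}$ over $\FF_p$, with coordinate $t$.
Call $u\in R_X^H$ \emph{special} if $u$ and $1-u$ are units. Such a $u$ is a
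map $X_H\to P$, and we obtain a degree-preserving homomorphism
\[
\beta:\pi_1(V)\longrightarrow\alpha(H)\xrightarrow{\ \alpha^{-1}}H
\longrightarrow\pi_1(P).
\]
Let $\kappa,\kappa'$ be the pullbacks by $\beta$ of the Kummer classes of $t$
and $1-t$. Put $U:=u\circ\psi$; it is a function on $\ol Y_H$, hence on $V$.
By theorem~\ref{th:local}, $\beta$ carries a decomposition group of a point
$z\in V$ into one of the point $U(z)\in P$. Therefore
\[
[\kappa]=U,\qquad[\kappa']=1-U.
\]
The classes $\kappa,\kappa'$ are defined in the same way on the smooth locus
of $W$.

\begin{lemma}\label{lem:cusp}
Let $\nu$ be a divisorial valuation of the function field of $V$. Then
$(\nu(\kappa),\nu(\kappa'))\in\Zh'^{\,2}$ lies on one of the three lines
$\Zh'\cdot(1,0)$, $\Zh'\cdot(0,1)$, $\Zh'\cdot(1,1)$.
\end{lemma}
\begin{proof}
Let $G$ be the maximal prime-to-$p$ quotient of $\pi_1(P_\FF)$. It is free on
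two generators, and each inertia group at $0$, $1$ or $\infty$ is a free
factor~\cite[XIII 2.12]{SGA1}. The Kummer classes of $t$ and $1-t$ map these
inertia groups onto the three lines. So we must show that the image
$J\subset G$ of the inertia group of $\nu$ lies in one of them.

The group $J$ is a quotient of $\Zh'(1)$. Choose an element of the
decomposition group of $\nu$ whose degree is an integer $m>0$. Its image
$\sigma$ under $\beta$ acts on $G$ by conjugation, and on $J$ by the $p^m$-th
power. We may assume that some Sylow subgroup $J_\ell$ of $J$ is nontrivial.

Let $N\subset G$ be open and characteristic. The subgroup $M:=J_\ell N$ is
stable under $\sigma$, and so defines a curve over $\FF_{p^m}$. The $\ell$-adic
Tate module of the Jacobian of its smooth completion is torsion free, and the
eigenvalues of $\sigma$ on it have absolute value $p^{m/2}$. Hence $J_\ell$
maps to zero there. Since $J_\ell$ generates $M/N$, the group $M/N$ is
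generated by inertia groups of cusps; being a cyclic $\ell$-group, it equals
one of them. Thus $J_\ell$ fixes a cusp of the covering defined by $N$.

In the limit over $N$ we find an inertia group containing $J_\ell$. A free
factor contains the centralizer of each of its nontrivial
elements~\cite[9.1.12]{RZ}, so this inertia group contains $J$.
\end{proof}

\begin{lemma}\label{lem:pencil}
If $U$ is not constant on $W$, there is a surjective morphism from $S$ to a
curve such that $U$ is constant on the intersection of $V$ with each fiber.
\end{lemma}
\begin{proof}
We may assume $d:=\dim S\geq2$.
Let $e_i\in\Zh'^{\,2}$ be the pair of coefficients of $E_i$ in $\dv\kappa$ and
$\dv\kappa'$, and let $E^*$ be the union of the $E_i$ with $e_i\neq0$.
Any two of the lines of lemma~\ref{lem:cusp} meet only in $0$, so each
component of $E^*$ belongs to exactly one line.
At least two lines occur, for otherwise one of $U$, $1-U$, $U/(1-U)$ would be
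constant by~\eqref{eq:product}.

Components $E_i$, $E_j$ of $E^*$ belonging to different lines are disjoint.
Indeed, if they met, blowing up would produce valuations with pairs $e_i+e_j$
and $2e_i+e_j$. Both pairs would have to lie on the third line, and then so
would $e_i$. We conclude that $E^*$ is disconnected.

Fix an ample class $L$ on $S$ and consider the form
$\langle\Theta,\Theta'\rangle=\Theta\cdot\Theta'\cdot L^{d-2}$ on divisors.
Let $E'$ be a connected component of $E^*$. For some $\ell$, the
$\ell$-component of $\dv\kappa$ or of $\dv\kappa'$ is nonzero along $E'$.
It is a $\ZZ_\ell$-combination of principal divisors and is supported on $E^*$,
so its part along $E'$ is orthogonal to every $E_i\subset E'$.
The Gram matrix of these $E_i$ is therefore singular.
Write a nonzero integral vector in its kernel as $\Theta_+-\Theta_-$, with
$\Theta_\pm$ effective and without common component.
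Then $\Theta':=\Theta_++\Theta_-$ is a nonzero effective divisor supported on
$E'$, and
$\langle\Theta',\Theta'\rangle=4\langle\Theta_+,\Theta_-\rangle\geq0$.

Let $\Theta''$ be obtained likewise from another connected component of $E^*$.
As $\langle\Theta',\Theta''\rangle=0$, the Hodge index theorem shows that
$\Theta'$ and $\Theta''$ are numerically proportional. Numerically trivial line
bundles over $\FF$ are torsion, so suitable multiples of $\Theta'$ and
$\Theta''$ are two fibers of a morphism $S\to\PP^1$. Every component of $E^*$
misses one of these fibers, so it is vertical.

Let $\Lambda_0\subset\Lambda$ be the subgroup of vertical divisors. Since
$\Zh'$ is flat over $\ZZ$, we have $\dv\kappa\in\Lambda_0\otimes\Zh'$.
A unit with vertical divisor comes from the curve in the Stein factorization of
$S\to\PP^1$, and the lemma follows from~\eqref{eq:product}.
\end{proof}

To pass from special units to arbitrary functions we use the map
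\[
h:P\to\A^1,\qquad h(t)=t^p+t^{-1}+(t-1)^{-p}.
\]
It has poles exactly at $0,1,\infty$, and $dh=-t^{-2}dt$, so it is finite and
\'etale.\footnote{Maps of this kind go back to Abhyankar; see
Katz~\cite{Katz}.}
Hence every $f\in R_X$ equals $h(u)$ for some special $u\in R_X$.

\begin{proposition}\label{prop:zeros}
Let $f$ be a regular function on $\ol X_H$, let $W\subset\ol Y_H$ be closed and
irreducible of dimension $d$, and let $Z\subset W$ be the set of zeros of
$f\circ\psi$. If $Z\neq W$, then
\begin{enumerate}[label=(\roman*)]
\item $\#_nZ=o(q_n^d)$, and
\item either $Z$ is closed, or it contains infinitely many irreducible closed
subsets of dimension $d-1$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume $Z$ nonempty, so that $d>0$. Shrinking $H$ without changing
$\Delta_H$, we may assume $f\in R_X^H$. Write $f=h(u)$ and let $H'\subset H$ be
the stabilizer of $u$; then $X_{H'}$ is a component of $X_H\times_{\A^1}P$.
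Let $W'\subset\ol Y_{H'}$ be an irreducible component of the preimage of $W$.
The map $W'\to W$ is finite and surjective. The preimage $Z'\subset W'$ of $Z$
is a finite union of level sets of $U=u\circ\psi$, and $U$ is not constant on
$W'$.

Choose an alteration $V\to W'$. By~\eqref{eq:product}, $\dv\kappa\neq0$, so
lemma~\ref{lem:density} applies on the smooth locus of $W'$ and gives
$\#_nZ'=o(q_n^d)$. For large $n$ the roots of $h$ lie in $k_n$, so every point
of $\ol X_{H'}$ over a $k_n$-rational zero of $f$ is $k_n$-rational.
Transporting this by $\varphi$ gives $\#_nZ\leq\#_nZ'$, whence (i).

By lemma~\ref{lem:pencil}, $Z$ is the image under the proper map $V\to W$ of a
union of nonempty fibers of a nonconstant map from $V$ to a curve.
If these fibers are finite in number, $Z$ is closed. If not, their images
contain infinitely many divisors, because $V\to W$ is generically finite.
\end{proof}

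\begin{proof}[Proof of theorem~\ref{th:homeo}]
Say that an irreducible closed subset $Z\subset\ol X_H$ is \emph{matched} if
$\varphi(Z)$ is closed and irreducible. By symmetry it is enough to show that
every $Z$ is matched. Note that two constructible sets which correspond under
$\varphi$ have the same dimension, as one sees by counting points.

\textsc{Step 1.} If $A\subset\ol X_H$ and $\varphi(A)$ are both constructible,
then the irreducible components of the closure of $A$ are matched.

We argue by induction on $d=\dim A$. Let $Z$ be a component of dimension $d$.
Apply proposition~\ref{prop:zeros}\,(i) to equations of $Z$: each
$d$-dimensional component $W$ of the closure of $\varphi(A)$ either lies in
$\varphi(Z)$, or satisfies $\#_n(W\cap\varphi(Z))=o(q_n^d)$.
Since $\#_n\varphi(Z\cap A)\sim q_n^d$, some $W$ lies in $\varphi(Z)$.
For the same reason some $d$-dimensional component of the closure of $A$ lies
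in $\psi(W)$. As $\psi(W)\subset Z$, we get $Z=\psi(W)$.
Now remove from $A$ all the components of dimension $d$. What is left is
constructible of smaller dimension and has constructible image, and the
induction hypothesis takes care of the other components.

\textsc{Step 2.} Let $T\subset\ol X_H$ be closed and irreducible. By step 1 for
$A=\ol X_H$, it lies in a matched subset; choose one, $Z$, of least dimension
$d$. If $T\neq Z$, take a function $f$ vanishing on $T$ but not on $Z$, and let
$A$ be its set of zeros in $Z$. Then $\#_n\varphi(A)=O(q_n^{d-1})$, which
excludes the second alternative in proposition~\ref{prop:zeros}\,(ii).
So $\varphi(A)$ is closed, and by step 1 the components of $A$ are matched.
One of them contains $T$, contrary to the choice of $Z$.
\end{proof}

\section{Reducing to Tamagawa's theorem}\label{sec:curves}
We use Tamagawa's theorem~\cite[0.6, 4.3]{Tamagawa} in the following form.
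If $C$ and $C'$ are smooth connected affine curves over finite fields, then
every isomorphism $\pi_1(C)\to\pi_1(C')$ is induced by an equivariant
isomorphism of schemes between their universal coverings.
To apply it we need to know that the fundamental group of a curve survives in
that of the ambient scheme.

\begin{lemma}\label{lem:inject}
Let $C\subset X_H$ be a closed integral curve with normalization $C^\nu$.
Then $\pi_1(C^\nu)\to\pi_1(X_H)$ is injective.
\end{lemma}
\begin{proof}
We show that every connected finite \'etale covering $T\to C^\nu$ is dominated
by a component of the pullback of a covering of $X_H$.
Choose a finite field $k$ such that all points of $T\otimes_{\FF_p}k$ over the
singular points of $C$ are $k$-rational. Numbering the points in each of the
corresponding fibers gives a descent datum for $T\otimes k$ along
$C^\nu\otimes k\to C\otimes k$, which is effective~\cite[IX 4.7]{SGA1}.
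So $T\otimes k$ is the pullback of a finite \'etale covering $T_0\to C$.

Let $y_1,\ldots,y_m$ generate $\OO(T_0)$ as an $\OO(C)$-module. Since $T_0$ is
\'etale over $C$, so do their $p$-th powers, and we can write
\[
y_i^{p^2}+y_i=\sum\nolimits_j c_{ij}\,y_j^p,\qquad c_{ij}\in\OO(C).
\]
Lift the $c_{ij}$ to $X_H$. The same equations then define a finite \'etale
covering of $X_H$, whose restriction to $C$ contains $T_0$ as an open and
closed subscheme.
\end{proof}

Call a function $g:W\to\FF$ on a variety over $\FF$ \emph{algebraic} if
$\Fr^m\circ g$ is regular for some integer $m$. The algebraic functions form
the ring $\OO(W)^\perf$.

\begin{lemma}\label{lem:algebraic}
\begin{enumerate}[label=(\roman*)]
\item Let $V\to W$ be proper and surjective, with $W$ affine. A function on $W$
is algebraic if its pullback to $V$ is.
\item Let $g$ be a nonconstant algebraic function on an irreducible curve and
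$c\in\Zh$. If $\Fr^c\circ g$ is algebraic, then $c\in\ZZ$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We may assume the pullback regular. The graph of the function is then the
image of $V\to W\times\A^1$, so it is closed, and it is finite and bijective
over $W$. Such a map is a universal homeomorphism, and becomes an isomorphism
on perfections~\cite[3.8]{BS}.

(ii) We may assume both functions regular. The image of $(g,\Fr^c\circ g)$ is
dense in an irreducible plane curve whose two projections are generically
injective, hence purely inseparable. So for some $m\in\ZZ$ the automorphism
$\Fr^{c-m}$ agrees outside a finite set with a fractional linear
transformation. That transformation is additive and multiplicative, so it is
the identity, and $c=m$.
\end{proof}

\begin{proposition}\label{prop:exponent}
Let $W\subset\ol Y_H$ be closed and irreducible of positive dimension.
There is $c\in\Zh$ such that $\Fr^{-c}\circ f\circ\psi$ is algebraic on $W$ for
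every regular function $f$ on $\ol X_H$. The class of $c$ in $\Zh/\ZZ$ is
unique.
\end{proposition}
\begin{proof}
Uniqueness follows from lemma~\ref{lem:algebraic}\,(ii), since $\psi$ is
injective on any curve in $W$.

\textsc{Step 1.} Suppose $W$ is a curve. For the open subgroups $H'\subset H$
choose compatibly an irreducible component of the preimage of $W$ in
$\ol Y_{H'}$. In the limit we get an integral closed subscheme $\wt C'$ of
$\Spec R_Y$, lying over a curve $C'\subset Y_H$. By theorem~\ref{th:homeo},
$\psi$ carries it to an integral closed subscheme $\wt C$ of $\Spec R_X$, lying
over a curve $C\subset X_H$.

The stabilizer of $\wt C$ in $H$ is the image of $\pi_1(C^\nu)$. By
lemma~\ref{lem:inject} it is $\pi_1(C^\nu)$ itself, and the normalization
$\wt C^\nu$ is a universal covering of $C^\nu$. The same holds for $C'$, and
$\alpha$ maps one stabilizer onto the other. Tamagawa's theorem now gives an
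$\alpha$-equivariant isomorphism $\theta:\wt C^\nu\to\wt C'^\nu$.

If a closed point $z$ of $\wt C^\nu$ lies over $x\in\wt X$, its stabilizer is
open in $D_x$, and the image of this stabilizer under $\alpha$ fixes
$\theta(z)$. By lemma~\ref{lem:separate}, $\theta(z)$ lies over $\varphi(x)$.
The map $\theta^*$ acts on the constants $\FF$ by some $\Fr^c$. Writing
$f=\theta^*g$ on $\wt C^\nu$, we have $f(z)=\Fr^c(g(\theta z))$.
So $\Fr^{-c}\circ f\circ\psi$ becomes regular on a finite covering of $W$, and
it is algebraic by lemma~\ref{lem:algebraic}\,(i).

\textsc{Step 2.} For general $W$, we find one $c$ that works for all special
$u\in R_X^H$. Choose an alteration $V=S\minus E\to W$. By Bertini there is a
smooth connected curve $\Gamma\subset S$, transversal to $E$ and meeting every
$E_i$, such that the image of $\Gamma\cap V$ in $W$ is a closed curve.
Let $c$ be given by step 1 for that curve.

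Let $u$ be special, with $U=[\kappa]$ as in \S\ref{sec:topology}.
The automorphism $\Fr^{-c}$ acts on $\FF^\times$ as the exponent
$p^{-c}\in\Zh'^{\,\times}$. For some integer $m$ the function
$\Fr^{m-c}\circ U=[p^{m-c}\kappa]$ agrees on $\Gamma\cap V$ with a unit of
$\Gamma\cap V$. By lemma~\ref{lem:density}, this unit and the restriction of
$p^{m-c}\kappa$ have the same divisor on $\Gamma$. By the choice of $\Gamma$,
it follows that $p^{m-c}\dv\kappa$ lies in $\ZZ^I$.

This divisor also lies in $\Lambda\otimes\Zh'$, so its class in $\ZZ^I/\Lambda$
is killed by a power of $p$. After increasing $m$ it is the divisor of a unit
of $V$. By~\eqref{eq:product}, $\Fr^{m-c}\circ U$ is then regular on $V$, hence
algebraic on $W$.

\textsc{Step 3.} Let $f_1,\ldots,f_r$ generate the $\FF$-algebra
$\OO(\ol X_H)$. Write $f_j=h(u_j)$ with $u_j\in R_X^{H'}$ special, for some
open $H'\subset H$. Apply step 2 to a component $W'\subset\ol Y_{H'}$ of the
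preimage of $W$. As $h$ has coefficients in $\FF_p$, the functions
\[
\Fr^{-c}\circ f_j\circ\psi=h(\Fr^{-c}\circ u_j\circ\psi)
\]
are algebraic on $W'$, and therefore on $W$.
\end{proof}

We call the class of $c$ in $\Zh/\ZZ$ the \emph{exponent} of $W$.
By uniqueness, it does not change when $W$ is replaced by an irreducible closed
subset of positive dimension, or by a component of its preimage in some
$\ol Y_{H'}$.

\begin{proof}[Proof of theorem~\ref{th:isom}]
By the hypothesis and theorem~\ref{th:homeo}, any two irreducible components of
$\ol Y_H$ are linked by a chain of components in which consecutive members
share a curve. So all components of all the $\ol Y_H$ have the same exponent;
let $c$ represent it. Apply lemma~\ref{lem:algebraic}\,(i) to the disjoint
union of the components. We find that
\[
f\longmapsto\Fr^{-c}\circ f\circ\psi
\]
is a ring homomorphism $R_X^\perf\to R_Y^\perf$. It is $\alpha$-equivariant,
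because $\psi$ is equivariant and $\alpha$ preserves the degree.

There is a similar homomorphism in the other direction, with some $c'$ in place
of $c$. Both composites are $f\mapsto\Fr^{-c-c'}\circ f$, so $c+c'\in\ZZ$ by
lemma~\ref{lem:algebraic}\,(ii), and both homomorphisms are bijective.
Taking invariants gives an isomorphism between $X^\perf$ and $Y^\perf$ which
induces $\alpha$.

Conversely, any $\alpha$-equivariant isomorphism $R_X^\perf\to R_Y^\perf$
induces $\psi$ on closed points by theorem~\ref{th:local}. It therefore has the
form $f\mapsto\Fr^{-c''}\circ f\circ\psi$, and $c''-c\in\ZZ$ by
proposition~\ref{prop:exponent}. This is the uniqueness.
\end{proof}

\begin{proof}[Proof of theorem~\ref{th:main}]
Take $H=\Pi_X$. If $\dim X=0$, then $\ol X_H$ and $\ol Y_H$ are single points,
and $X\simeq\Spec k_H\simeq Y$. Otherwise all irreducible components of $X$ and
$Y$ have positive dimension, since these schemes are connected.

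The set $Y(\FF)$ of all morphisms $\Spec\FF\to Y$ is the union of the conjugates
of $\ol Y_H$ under $\Gal(\FF/\FF_p)$. So $\psi$ extends uniquely to a bijection
$Y(\FF)\to X(\FF)$ commuting with $\Fr$. By theorem~\ref{th:homeo} it carries
each irreducible component $Y_i$ of $Y$ onto an irreducible component $X_i$ of
$X$. By proposition~\ref{prop:exponent}, lemma~\ref{lem:algebraic}\,(i) and
Galois descent, there is $c_i\in\Zh$ such that
$\Fr^{-c_i}\circ\psi:Y_i(\FF)\to X_i(\FF)$ comes from a morphism
$Y_i^\perf\to X_i^\perf$. As in the previous proof, symmetry and
lemma~\ref{lem:algebraic}\,(ii) show that this morphism is an isomorphism.
We are free to change each $c_i$ by an integer.

Group the $Y_i$ into classes for the equivalence relation generated by having a
curve in common. Within a class the $c_i$ agree modulo $\ZZ$, and we take them
equal. Only finitely many points of $Y(\FF)$ lie on components from two
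different classes. Choose $N>0$ such that $\Fr^N$ fixes them all; it then fixes
their images under $\psi$ too. Since $\Zh=\ZZ+N\Zh$, we can arrange that every
$c_i$ lies in $N\Zh$.

Now the maps $\Fr^{-c_i}\circ\psi$ agree wherever two of them are defined, and
so do their inverses. By lemma~\ref{lem:algebraic}\,(i) they glue to mutually
inverse morphisms between $Y^\perf$ and $X^\perf$.
\end{proof}

\begin{remark}\label{rem:twist}
Different components can have different exponents. Let $X$ be the union of the
two axes in $\A^2_{\FF_p}$. Then $\Pi_X$ is the amalgam of the fundamental
groups of the axes over the decomposition group $D\simeq\Zh$ of the origin.
For $g\in D$, the identity on the first factor and conjugation by $g$ on the
second define a degree-preserving automorphism of $\Pi_X$. The resulting
$\varphi$ is the identity on one axis and $\Fr^{\deg g}$ on the other.
If $\deg g\notin\ZZ$ the two exponents differ, so this outer automorphism is
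not induced by any automorphism of $X^\perf$.
\end{remark}

\end{document}
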